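\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[letterpaper,margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lessapprox}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\bH}{\mathbf H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fb}{\mathfrak b}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sech}{sech}

\begin{document}

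\title[Radiation damping of the $\phi^4$ kink]{Radiation damping of the $\phi^4$ kink \\ on all polynomial time scales}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Manton--Merabet damping law for the kink of the $\phi^4$ model. For odd Schwartz perturbations of size $\eps$ and for every $N$, the internal mode decays at the rate $t^{-1/2}$, with the predicted constant, up to time $\eps^{-N}$. Decay rates were previously available up to times $\eps^{-4+}$, where the focusing self-interaction of the emitted radiation ceases to be perturbative. Our proof does not require the radiation to disperse. We show instead that very little of it returns to the kink. The main tool is a multiscale interaction Morawetz estimate whose frequency cut-offs move in time so as to avoid all solitons that may have formed.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

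We study odd solutions to the $\phi^4$ equation
\begin{equation}\label{phi4}
\left\{\begin{aligned}
(\partial_t^2-\partial_x^2)\phi&=\tfrac12(\phi-\phi^3)\ \text{ on }\mathbb R^{1+1},\\
(\phi,\partial_t\phi)|_{t=0}&=(H+\eps u_0,\eps u_1),
\end{aligned}\right.
\end{equation}
where $H(x)=\tanh(x/2)$ is the kink and $u_0,u_1$ are real, odd Schwartz functions. The units are chosen so that the vacua $\pm1$ have mass one. Our goal is to determine how fast the kink relaxes.

\subsection{Motivation}

The perturbation $u=\phi-H$ satisfies
\begin{equation}\label{equ}
(\partial_t^2+L)u=\cN:=-\tfrac32Hu^2-\tfrac12u^3,\qquad L=-\partial_x^2+1-V,\qquad V=\tfrac32\sech^2(x/2).
\end{equation}
On odd functions, $L$ has continuous spectrum $[1,\infty)$ and a single eigenvalue $\lambda^2=\frac34$. The normalized eigenfunction $Y=\frac{\sqrt3}{2}\tanh(x/2)\sech(x/2)$ is the \emph{internal mode}. We write
\begin{equation}\label{decomp}
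u=a(t)Y+\eta,\qquad \jap{Y,\eta}=0,\qquad z=a+i\lambda^{-1}\dot a .
\end{equation}
Since $2\lambda>1$, the quadratic term converts the oscillation of the internal mode into radiation. Manton and Merabet~\cite{MM} deduced from a formal energy balance that $|z|^{-2}$ grows linearly in time; see also~\cite{BO}.

The obstacle to a proof is the resonance phenomenon discovered by Lindblad, L\"uhrmann and Soffer~\cite{LLS}: a localized source that oscillates at a frequency in the continuous spectrum and decays like $t^{-1}$ produces a wave that decays abnormally slowly along two rays. In~\cite{LLS} the source comes from the threshold resonance, and its coupling to a non-localized quadratic or cubic term is left as an open problem. For the $\phi^4$ kink the internal mode supplies such a source, the rays are $|x|=\sqrt{2/3}\,t$, and both non-localized terms are present. Their combined effect is focusing. The emitted pulse has amplitude $\eps^2$ and length $\eps^{-2}$, so on the time scale $\eps^{-4}$ it is formally a solution of size one to the focusing cubic Schr\"odinger equation. Beyond that time one faces a large data problem in which solitons cannot be ruled out.

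\subsection{Main result}

We measure the radiation near the kink by
\[
|\eta(t)|_\loc:=\bigl\|\jap x^{-5}(\eta,\partial_x\eta,\partial_t\eta)(t)\bigr\|_{L^2_x}.
\]

\begin{theorem}\label{main}
There is an absolute constant $c>0$ with the following property. Let $u_0,u_1$ be real, odd Schwartz functions and let $N\ge3$. Then there exist $\eps_0,C>0$ such that for $0<\eps\le\eps_0$ the solution to \eqref{phi4} satisfies, for all $0\le t\le\eps^{-N}$,
\begin{equation}\label{thm1}
|z(t)|\le\frac{C\eps}{(1+\eps^2t)^{1/2}},\qquad
|\eta(t)|_\loc\le\frac{C\eps}{\jap t^{3/2}}+\frac{\eps^{1+c}}{(1+\eps^2t)^{1/2}},\qquad
\sup_{|x|\le t/4}|\eta(t,x)|\le\frac{\eps^c}{\jap t^{1/2}}.
\end{equation}
If $z(0)\ne0$, then uniformly for $0\le t\le\eps^{-N}$,
\begin{equation}\label{thm2}
|z(t)|^2=\bigl(1+O(\eps^c)\bigr)\frac{|z(0)|^2}{1+\Gamma|z(0)|^2t},\qquad
\Gamma=\frac{9\sqrt6\,\pi^2}{16\sinh^2(\sqrt2\,\pi)}\approx0.00753 .
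\end{equation}
\end{theorem}

\begin{remark}
The initial radiation may be as large as the internal mode. If $z(0)\neq0$ and $\eps^{-2}\ll t\le\eps^{-N}$, then $|z(t)|\sim(\Gamma t)^{-1/2}$ whatever the data. In particular the bound for $z$ in \eqref{thm1} is sharp.
\end{remark}

\begin{remark}
Theorem~\ref{main} is not global in time, since $\eps_0$ depends on $N$, and it does not cover perturbations that are not odd. It asserts no decay near the rays $|x|=\sqrt{2/3}\,t$. Heuristically, small breather-like waves traveling along these rays radiate at an exponentially small rate~\cite{SK}, partly towards the kink. An analysis for all times would have to address this effect.
\end{remark}

\subsection{Related works}

The kink is orbitally stable by~\cite{HPW}. Kowalczyk, Martel and Mu\~noz~\cite{KMM} proved that small odd perturbations of finite energy tend to zero locally, without a rate. Their virial approach has been extended to other models in~\cite{KMMV,KM,CM,CLY}. The result closest to ours is due to Delort and Masmoudi~\cite{DM}, who obtained decay rates for smooth, localized, odd perturbations of the $\phi^4$ kink for $t\le\eps^{-4+}$. Their estimates hold on the whole line. Ours are confined to a cone, but reach arbitrary powers of $\eps^{-1}$.

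Global damping laws in one dimension are known when the nonlinearity is weaker at spatial infinity. Kopylova and Komech~\cite{KK} treated potentials that are very flat at the vacua, and Chen, Diebou, Kairzhan and Pusateri~\cite{CDKP} recently reached a quartic non-localized term. The damping mechanism goes back to Sigal~\cite{Sig} and Soffer--Weinstein~\cite{SW}; see~\cite{LP} for quadratic equations in three dimensions. For one-dimensional quadratic Klein--Gordon equations without an internal mode we refer to~\cite{Del,LLS,LLSS,GP,LS1,LS2,CL}.

\subsection{Proof ideas}

The law \eqref{thm2} follows from the Fermi golden rule once the waves that the far field sends back to the kink are $o(T^{-1/2})$ in $L^2_t([T,2T])$. We estimate them in hyperbolic coordinates $(\rho,y)$, as in~\cite{Kl,Del,LiSo}. There a wave that has traveled freely from the kink for a long time has small frequency relative to $\rho$, whether or not it is a soliton. We show that the mass at all other frequencies is of size $\rho^{-1}$, up to small losses.

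For low frequencies, a Birkhoff normal form combined with Shatah's transformation~\cite{Sh} leads to an equation that conserves mass and momentum. Mass can then move in frequency only through interactions of waves with different velocities. Such interactions are measured by interaction Morawetz functionals, a device from~\cite{PV} that is related to Glimm's interaction potential~\cite{Gl}. Ifrim and Tataru~\cite{IT1,IT2} developed frequency localized versions. In the focusing case their estimates last for a fixed power of the size of the data. A soliton sitting on a frequency cut-off produces errors that do not decay in time.

We let the cut-offs move, so that they always lie where the spectral density is small at all scales. Conservation of momentum shows that such a place can deteriorate only through further interactions (Lemma~\ref{persist}), and averaging over the cut-offs makes the errors summable. The interactions are then bounded by $\eps$ times those in a larger class. Starting from the trivial bound, which is linear in time, finitely many iterations remove any polynomial loss. Finally, the low frequencies move so slowly in $y$ that the non-perturbative region never reaches the kink.

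\section{Preliminaries}

\subsection{Notation and conventions}

We fix the data and $N$. Two small absolute constants, first $c_0\le\frac14$ and then $\gamma$, are chosen at the end of the proof. We set
\[
K:=\eps^\gamma .
\]
Constants in $\lesssim$ and $\simeq$ may depend on $N$, $\gamma$ and the data. We write $A\les B$ if $A\le K^{-C}B$ for small $\eps$, with an \emph{absolute} exponent $C$. Thus $\les$ absorbs constants and powers of $\log(1/\eps)$. In a gain $\eps^c$, the exponent $c>0$ is absolute and, until the last subsection, independent of $c_0$ and $\gamma$. Such a gain beats every loss in $\les$. Quantities that are $O(\eps^M)$ for all $M$ are called negligible. We put $\cA g(x)=g(x)-g(-x)$.

\emph{From now on we translate time so that the data are given at $t_0:=\eps^{-2}$.} Orbital stability~\cite{HPW} gives
\begin{equation}\label{orb}
|z(t)|+\|(\eta,\partial_t\eta)(t)\|_{H^1\times L^2}\lesssim\eps\quad\text{for all }t .
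\end{equation}
The energy of $\phi$ in $|x|\ge t-t_0+R$ is non-increasing. Hence for $t\le\eps^{-3N}$ the energy norm of $\eta$ in $|x|\ge t-t_0/2$ is negligible, with any polynomial weight.

\subsection{Decay estimates}

The generalized eigenfunctions of $L$ are $e^{ix\xi}m(x,\xi)$, where
\[
m(x,\xi)=\frac{3H^2-1-4\xi^2-6i\xi H}{\sqrt{(1+4\xi^2)(4+4\xi^2)}} .
\]
The transform $\tilde g(\xi)=(2\pi)^{-1/2}\int e^{-ix\xi}\,\overline m\,g\,dx$ diagonalizes $LP_c$, where $P_c$ projects onto the continuous spectrum. It maps Schwartz functions to Schwartz functions. Let $G(t)=L^{-1/2}\sin(t\sqrt L)P_c$.

\begin{lemma}\label{decay}
For odd $g$ we have $|G(t)g|_\loc\lesssim\jap t^{-3/2}\|\jap x^5g\|_{L^2}$. The same decay holds for $\cos(t\sqrt L)P_cg$ if $g$ is odd and Schwartz. Moreover,
\begin{equation}\label{disp}
\Bigl|\int e^{i(x\xi\pm t\jap\xi)}b(\xi)\,d\xi\Bigr|\lesssim\jap{|t|+|x|}^{-1/2}\|\jap\xi^3b\|_{W^{1,1}} .
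\end{equation}
\end{lemma}

\begin{proof}
These estimates are standard; compare~\cite{LLSS}. The function $m$ is a polynomial in $H$ whose coefficients are symbols of order zero. For $|\xi|\ge1$, two integrations by parts in $\xi$ and Plancherel's theorem give the rate $t^{-2}$. For $|\xi|\le2$ we antisymmetrize the kernel in both space variables. As $m(\cdot,0)$ is even, the amplitude then vanishes to second order at $\xi=0$. One integration by parts and van der Corput's lemma bound the kernel by $\jap t^{-3/2}\jap x^3\jap{x'}^3$. Estimate \eqref{disp} follows from van der Corput's lemma if $|x|\le2|t|$, and from an integration by parts otherwise.
\end{proof}

\subsection{The Fermi golden rule}

Let $q=-\frac32HY^2$ and $\hat g(\sigma)=\int_0^\infty\jap{q,G(\tau)q}e^{i\sigma\tau}\,d\tau$.

\begin{lemma}\label{fgr}
We have $\Im\hat g(2\lambda)=2\lambda\Gamma$.
\end{lemma}

\begin{proof}
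Since $\jap\xi=2\lambda$ exactly for $\xi=\pm\sqrt2$, the spectral theorem gives $\Im\hat g(2\lambda)=\pi|\tilde q(\sqrt2)|^2/\sqrt2$. Put $Q=2\sqrt2$ and $J_l=\int e^{-iQs}\tanh^l(s)\sech^2(s)\,ds$. Then $J_0=\pi Q/\sinh(\pi Q/2)$ and $(l+2)J_{l+1}=lJ_{l-1}-iQJ_l$. Hence $J_3=0$, $J_4=-\frac35J_0$ and $J_5=\frac{iQ}{10}J_0$. As $q=-\frac98H^3(1-H^2)$,
\[
|\tilde q(\sqrt2)|^2=\frac1{2\pi}\cdot\frac1{108}\Bigl|\frac94\,(3J_5-9J_3+3iQJ_4)\Bigr|^2=\frac{27\pi}{8\sinh^2(\sqrt2\pi)} .\qedhere
\]
\end{proof}

\section{Dynamics near the Kink}

\subsection{Bootstrap assumptions}

Equation \eqref{equ} is equivalent to
\begin{equation}\label{system}
\ddot a+\lambda^2a=q_2a^2+q_3a^3+2a\jap{q,\eta}+O\bigl(a^2|\eta|_\loc+|\eta|_\loc^2\bigr),\qquad(\partial_t^2+L)\eta=P_c\cN,
\end{equation}
with constants $q_2,q_3$. Let $\eta_{data}$ be the linear evolution of the data of $\eta$, and let
\[
\eta_{main}=\int_{t_0}^ta(s)^2G(t-s)q\,ds,\qquad\eta_0=\eta_{data}+\eta_{main},\qquad\eta_{rest}=\eta-\eta_0 .
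\]
Given $t_0+1\le T_*\le t_0+\eps^{-N}$, put $\|g\|_*^2=\int_{t_0}^{T_*}t\,|g(t)|_\loc^2\,dt$. Until the end of the proof we assume
\begin{equation}\label{boot}
|z(t)|\le C_*t^{-1/2}\ \text{ on }[t_0,T_*],\qquad\|\eta_{rest}\|_*\le\eps^{c_0} .
\end{equation}
For large $C_*$ this holds when $T_*=t_0+1$, because $\eta_{rest}=O(\eps^2)$ up to that time.

Lemma~\ref{decay} gives $|\eta_{data}|_\loc\lesssim\eps\jap{t-t_0}^{-3/2}$ and $|\eta_{main}|_\loc\lesssim t^{-1}$. Therefore $\|\eta\|_*\les1$. Energy estimates with the weight $\jap x^{-5}$ on time intervals of bounded length, together with \eqref{system}, now yield
\begin{equation}\label{ptwise}
|z|\lesssim t^{-1/2},\qquad|\eta|_\loc\les t^{-1/2},\qquad|\eta_{rest}|_\loc\les\eps^{c_0}t^{-1/2},\qquad|\dot z+i\lambda z|\les t^{-1}
\end{equation}
on the slightly longer interval $[t_0,T_*+1]$.

\subsection{The equation for the amplitude}

\begin{proposition}\label{ode}
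On $[t_0,T_*]$ there is a function $E=(1+O(\eps))|z|^2$ such that
\[
\dot E=-\Gamma E^2+R,\qquad\int_{t_0}^{T_*}t|R|\,dt\les\eps^{c_0} .
\]
\end{proposition}

\begin{proof}
Let $E_1=|z|^2-2\lambda^{-2}(q_2a^3/3+q_3a^4/4)$. By \eqref{system},
\[
\dot E_1=2\lambda^{-1}\Im(z^2)\jap{q,\eta}+O\bigl(t^{-3/2}|\eta|_\loc+t^{-1/2}|\eta|_\loc^2\bigr).
\]
The error term, the contributions of $\eta_{data}$ and $\eta_{rest}$, and the times $t\le t_0+\eps^{-1/2}$ can all be put into $R$. For later times we split the integral defining $\eta_{main}$ at $\tau=t-s=\eps^{-1/2}$. We use Lemma~\ref{decay} for larger $\tau$, and $|z(t-\tau)-e^{i\lambda\tau}z(t)|\les\tau/t$ for smaller $\tau$. This gives
\[
\bigl|\jap{q,\eta_{main}}-\tfrac12\Re\bigl(z^2\hat g(2\lambda)\bigr)-\tfrac12|z|^2\hat g(0)\bigr|\les\eps^{1/4}t^{-1}.
\]
By Lemma~\ref{fgr}, $\dot E_1$ therefore equals $-\Gamma|z|^4$ plus a combination of $z^4$, $|z|^2z^2$ and their conjugates, up to acceptable errors. By \eqref{ptwise} these monomials are time derivatives of multiples of themselves, up to errors $\les t^{-5/2}$. We absorb them into $E$.
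\end{proof}

\subsection{The explicit part of the radiation}

Hyperboloids contain points with $t>T_*+1$. For $s>T_*+1$ we therefore replace $z(s)$, in the definition of $\eta_{main}$ only, by the continuous extension of the form $\mathrm{const}\cdot e^{-i\lambda s}s^{-1/2}$. As for $\eta$, the energy of $\eta_0$ in $|x|\ge t-t_0/2$ is negligible.

\begin{lemma}\label{eta0}
For $|x|\le0.77\,t$ and $t_0\le t\le\eps^{-3N}$,
\[
|\eta_0|+|\partial_{t,x}\eta_0|\les\eps^{1/4}t^{-1/2}+\eps\jap{t-t_0+|x|}^{-1/2}.
\]
\end{lemma}

\begin{proof}
For $\eta_{data}$ use \eqref{disp}. Up to bounded functions of $x$, the function $\eta_{main}$ and its derivatives are sums of terms
\[
\int_{t_0}^t\!\int e^{i(x\xi\pm(t-s)\jap\xi)}b(\xi)e^{ij\lambda s}\alpha_j(s)\,d\xi\,ds,\qquad j\in\{0,\pm2\},
\]
with $b$ Schwartz, $|\alpha_j|\lesssim s^{-1}$ and $|\dot\alpha_j|\les s^{-3/2}$. Let $\nu=\eps^{1/2}$. Where $||\xi|-\sqrt2|\gtrsim\nu$ we integrate by parts in $s$. By \eqref{disp} the result is $\les\nu^{-1}(\eps t^{-1/2}+\eps^2\jap{t-t_0+|x|}^{-1/2})$. Where $||\xi|-\sqrt2|\lesssim\nu$, the $\xi$-integral is negligible unless $||x|-\sqrt{2/3}\,(t-s)|\lesssim\nu t$, because $\nu^2t\ge\eps^{-1}$. This confines $s$ to an interval of length $O(\nu t)$ on which $s\ge t/20$. By \eqref{disp} the contribution is $\lesssim t^{-1}(\nu t)^{1/2}$.
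\end{proof}

\section{The Far Field Equation}

\subsection{Reduction to the vacuum equation}

Let $\theta$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Let $\chi$ be smooth and supported in $[-1,\infty)$, with $\chi(x)+\chi(-x)=1$. Set
\[
\Theta=\theta(t-t_0)\,\theta\bigl(4(t-|x|)/t_0-1\bigr),\qquad U=\chi\Theta\eta,\qquad\text{so that }\cA U=\Theta\eta .
\]
With $\Box=\partial_t^2-\partial_x^2$ we define $F$, $\cN_\infty$ and $\cN_1$ by
\begin{equation}\label{vac}
(\Box+1)U+\tfrac32U^2+\tfrac12U^3=F,\qquad\cN_\infty=-\cA\bigl(\tfrac32U^2+\tfrac12U^3\bigr),\qquad\cN=a^2q+\cN_\infty+\cN_1 .
\end{equation}
Every term in $F$ and $\cN_1$ has an exponentially decaying coefficient, or is supported where $\Theta\neq1$. Hence for every $M$ and $t\le\eps^{-3N}$, up to negligible errors,
\begin{equation}\label{source}
\|\jap x^MF\|_{L^2_x}+\eps^{-1}\|\jap x^M\cN_1\|_{L^2_x}\lesssim_Ma^2+|\eta|_\loc+\eps1_{[t_0,t_0+1]}(t).
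\end{equation}
Let $U_{lin}$ be the retarded solution to $(\Box+1)U_{lin}=F$. We call
\[
\eta_{in}:=\cA(U-U_{lin})
\]
the \emph{incoming field}. It solves $(\Box+1)\eta_{in}=\cN_\infty$, so that $\eta_{rest}=P_c\eta_{in}+\int_{t_0}^tG(t-s)(V\eta_{in}+\cN_1)\,ds$. By Lemma~\ref{decay} and $(t/s)^{1/2}\jap{t-s}^{-3/2}\lesssim\jap{t-s}^{-1}$,
\begin{equation}\label{reduce}
\|\eta_{rest}\|_*\les\|\eta_{in}\|_*+\eps .
\end{equation}
Our task is thus to estimate $\eta_{in}$.

\subsection{Hyperbolic coordinates}

Let $t=\rho\cosh y$ and $x=\rho\sinh y$, with $t_0/2\le\rho\le T_*$. The function $w=\rho^{1/2}U$ has compact support in $y$, vanishes near $\rho=t_0/2$, and solves
\[
w_{\rho\rho}-\rho^{-2}w_{yy}+\bigl(1+\tfrac14\rho^{-2}\bigr)w+\tfrac32\rho^{-1/2}w^2+\tfrac12\rho^{-1}w^3=\rho^{1/2}F .
\]
In this region $F$ is negligible for $|x|\ge\eps^{-1}$, and $0\le t-\rho\le1$ for $|x|\le\eps^{-1}$. So only the times covered by \eqref{ptwise} enter through $F$. Since $|U|\lesssim\eps$, the energy
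\[
\mathcal E=\int\tfrac12\bigl(w_\rho^2+\rho^{-2}w_y^2+w^2+\rho^{-1/2}w^3\bigr)+\tfrac18\rho^{-1}w^4\,dy
\]
is coercive and satisfies $\mathcal E'\le C\eps\rho^{-1}\mathcal E+\int\rho^{1/2}Fw_\rho\,dy$. By \eqref{source} and $\|\eta\|_*\les1$ we get $\mathcal E\les\eps^2$.

Let $\omega=\jap{D_y/\rho}$ and
\[
v=v[U]:=2^{-1/2}\bigl(\omega^{1/2}w+i\omega^{-1/2}w_\rho-i(\partial_\rho\omega^{-1/2})w\bigr).
\]
Then $w=(2\omega)^{-1/2}(v+\bar v)$, and a direct computation gives
\begin{equation}\label{eqv}
(i\partial_\rho-\omega)v=\partial_{\bar v}\mathcal H(v)+f+O(\rho^{-2})(v+\bar v),\qquad\mathcal H=\int\tfrac12\rho^{-1/2}w^3+\tfrac18\rho^{-1}w^4\,dy .
\end{equation}
Here $f=-(2\omega)^{-1/2}\rho^{1/2}F$, and $O(\rho^{-2})$ is a Fourier multiplier of that size.

We divide $[t_0/2,T_*]$ into $O(\log\frac1\eps)$ \emph{blocks} $[T,\Lambda T]$, the last of which may be shorter. The large constant $\Lambda=\Lambda(N,\gamma)$ is fixed in Section~\ref{sec:high}. On a block we use the variable $X=Ty$, rescale functions unitarily in $L^2$, and call $p$ the frequency dual to $X$. Thus
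\[
\omega=\jap{\alpha p},\qquad\alpha=T/\rho\in[\Lambda^{-1},1].
\]
Norms refer to $(\rho,X)$ on a block, except for $\|g\|_\bH:=\|g\|_{H^{1/2}(dy)}$. The linear flow preserves $\|\cdot\|_\bH$. The multiplier $P_{\le R}$ has a smooth even symbol equal to $1$ for $|p|\le R$ and to $0$ for $|p|\ge2R$, and $P_{>R}=1-P_{\le R}$. The local size of $g$ is measured by
\begin{equation}\label{sharp}
g^\sharp(X)=\int\jap{X-X'}^{-20}\,\|\jap D^{3/8}g\|_{L^2(X'-1,X'+1)}\,dX' .
\end{equation}
By Plancherel's theorem and the Cauchy--Schwarz inequality,
\begin{equation}\label{Hineq}
\|g\|_\bH\lesssim T^{1/2}\|g\|_{H^{1/2}},\qquad\|P_{>K}g\|_{H^{1/2}}+\|g^\sharp\|_{L^\infty}\les T^{-1/2}\|g\|_\bH .
\end{equation}
The bounds obtained so far read, for every $M$,
\begin{equation}\label{vbounds}
\begin{gathered}
\|v\|_{L^\infty H^{1/2}}\les\eps,\\
\|\jap X^M\jap D^{1/2}f\|_{L^2L^2}+\|\jap X^{-5}v^\sharp\|_{L^2L^2}+\|\jap X^5v^\sharp\|_{L^2L^\infty(X\le0)}\les T^{-1/2}.
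\end{gathered}
\end{equation}
For the local bounds on $v$ we used $\|\eta\|_*\les1$ where $|X|\le T^{1/2}/\Lambda$, the energy bound elsewhere, and the support of $\chi$. We call $r$ a \emph{remainder} if $\|r\|_{L^1H^{1/2}}\les T^{-1}$ on every block. The total contribution of a remainder to Duhamel's formula is $\les\eps$ in $\bH$.

\subsection{Normal form transformation}

A translation invariant, real-multilinear operator $B$ is \emph{admissible} if
\[
\|\jap D^{1/2}B(g_1,\dots,g_l)\|_{L^2(X-1,X+1)}\lesssim g_1^\sharp(X)\cdots g_l^\sharp(X),
\]
and if this remains true with any larger exponent in place of $20$ in \eqref{sharp}. Compositions of admissible operators are admissible. An operator with symbol $b$ is admissible if $\jap{\sum p_i}^{1/2}\prod\jap{p_i}^{-3/8}b$ and all its derivatives are $\lesssim(\prod\jap{p_i}/\max\jap{p_i})^{-3/4}$. Indeed, Young's inequality gives the $L^2$ bound, and the derivatives give the decay away from the diagonal. This criterion applies to $\partial_{\bar v}\mathcal H$. Let $n=10N$.

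\begin{proposition}\label{nf}
There is $p_*=p_*(N)>0$ and a change of variables $\psi=v+\cT(v)$, defined independently of the blocks, such that
\begin{equation}\label{eqpsi}
(i\partial_\rho-\omega)\psi=\cZ(\psi)+\cM(\psi)+T^{-1}\cQ(\psi)+f+r
\end{equation}
with a remainder $r$. Here $\cT,\cZ,\cM,\cQ$ are admissible polynomials of degree at most $n$ that depend on $\rho$, and:
\begin{itemize}
\item $\cT$ is at least quadratic, $\cQ$ is quadratic, and $\cZ$, $\cM$ are at least cubic;
\item $\cM$ and $\cQ$ vanish on functions with frequencies in $|p|\le p_*$;
\item $\cZ=\partial_{\bar\psi}\mathcal H_0$, where $\mathcal H_0$ is real, is invariant under $\psi\mapsto e^{i\theta}\psi$, and has smooth, even, compactly supported symbols.
\end{itemize}
\end{proposition}

\begin{proof}
Let $S$ be a smooth even cut-off to $|D_y/\rho|\le\frac1{4n}$, and consider first the Hamiltonian $\mathcal H(Sv)$. Its terms of degree $l$ have symbols $\rho^{1-l/2}h(\rho,\xi_1/\rho,\dots,\xi_l/\rho)$. Here $h$ is smooth and even, all frequencies lie in the support of $S$, and all $(\rho\partial_\rho)^jh$ obey uniform bounds. Poisson brackets preserve this class.

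If a monomial of degree at most $n+1$ is not gauge invariant, its divisor $\Omega=\sum\pm\omega(\xi_i)$ satisfies $|\Omega|\ge\frac12$. For a symbol $b$ of such a monomial, the homological equation $(\partial_\rho+i\Omega)g=-b$ is solved by $g=i\Omega^{-1}b+i\Omega^{-1}\partial_\rho(i\Omega^{-1}b)$, up to a relative error $O(\rho^{-2})$. Successive Lie transforms, truncated at degree $n$, give a polynomial map $v\mapsto v+\cT_S(v)$. It conjugates the equation with Hamiltonian $\mathcal H(Sv)$ to $(i\partial_\rho-\omega)\psi=\cZ(\psi)$, up to terms of degree larger than $n$ and terms with a factor $\rho^{-2}$.

Let $B$ be obtained from the quadratic part of $\partial_{\bar v}(\mathcal H(v)-\mathcal H(Sv))$ by dividing its symbols by $\Omega=\omega_0-s_1\omega_1-s_2\omega_2$. Here $s_i=\pm1$, $\omega_i=\jap{q_i}$, $q_i=\alpha p_i$ and $q_0=q_1+q_2$. The identity
\[
\frac1\Omega=-\frac{(\omega_0+s_1\omega_1+s_2\omega_2)(2q_1q_2-1+2s_1s_2\omega_1\omega_2)}{3+4(q_1^2+q_1q_2+q_2^2)}
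\]
shows that $\Omega^{-1}$ and its derivatives are $\lesssim\min(\omega_1,\omega_2)$. The symbols being divided are of size $(\omega_0\omega_1\omega_2)^{-1/2}$. So $B$ and $T\partial_\rho B$ are admissible.

We take $\cT=\cT_S+B$, compute the equation for $\psi$, and express $v$ in terms of $\psi$ up to degree $n$. The only quadratic term left is $i\partial_\rho B=:T^{-1}\cQ$. The terms of degrees $3$ to $n$ agree with $\cZ$ when the frequencies are so small that all cut-offs $S$ equal one. This defines $\cM$. Terms of higher degree are $O(\eps^{n/2})$. These, the $O(\rho^{-2})$ terms, and $d\cT(v)f$ are remainders by \eqref{vbounds}.
\end{proof}

Note that $\psi^\sharp\simeq v^\sharp$, so $\psi$ also satisfies \eqref{vbounds}. Gauge invariance gives a local conservation law: for real $\Psi$ and $\|\varphi\|_{L^\infty}\le1$,
\begin{equation}\label{localmass}
\Bigl|\Im\int\Psi\bar\varphi\,\cZ(\varphi)\,dX\Bigr|\lesssim\|\varphi\|_{L^\infty}^2\int|\Psi'|\,\bigl(\jap\cdot^{-2}*|\varphi|^2\bigr)\,dX .
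\end{equation}
Indeed, the left side is a multiple of $\partial_\tau\mathcal H_0(e^{i\tau\Psi}\varphi)|_{\tau=0}$. This is an integral against rapidly decaying kernels with a factor $\sum\pm\Psi(X_i)$, in which the two signs occur equally often.

\subsection{Local smoothing estimates}

Fix a power of two $\delta\simeq\eps^{2N+2}$ and set
\[
k_s(X)=s\jap{sX}^{-2},\qquad k(X)=(1+|X|)^{-1}(1+\delta|X|)^{-1}.
\]
The kernel $k$ is comparable to the sum of the $k_s$ over dyadic $s\in[\delta,1]$. We have $k_s*k_{s'}\le Ck_{\min(s,s')}$ with an absolute constant. Hence $\|k\|_{L^1}\les1$ and $k*k\les k$, with only logarithmic losses.

Given $d(\rho,X)\ge0$, let $\mu=k_{K^3}*(k+k*d)$ and $\Phi=\int_{-\infty}^X\mu$. Define
\[
\|g\|_S=\|g\|_{L^\infty H^{1/2}}+\|\mu^{1/2}\jap D^{1/2}g\|_{L^2L^2},\qquad
\|h\|_{S'}=\inf_{h=h_1+h_2}\|h_1\|_{L^1H^{1/2}}+\|\mu^{-1/2}\jap D^{1/2}h_2\|_{L^2L^2}.
\]
Observe that $\jap X^{-2}+k\les\mu$ and $|\partial_X\mu|\lesssim K^3\mu$, and that $\mu(X)\lesssim\jap{K^3(X-X')}^2\mu(X')$.

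\begin{lemma}\label{smooth}
Let $R,R'\simeq K$ with $R'\ge20R$. Suppose that $\Phi\les1$ and $|\partial_\rho\Phi|\le\alpha^2R\mu+e(\rho)$, where $\|e\|_{L^1}\les1$. If $P_{>R'}\bigl((i\partial_\rho-\omega)g-h\bigr)=0$, then
\[
\|P_{>R'}g\|_S\les\|P_{>R'}g(T)\|_{H^{1/2}}+\|h\|_{S'} .
\]
In particular this holds for $d=0$ and $R'=K$.
\end{lemma}

\begin{proof}
Let $g_+$ be the positive frequency part of $\jap D^{1/2}P_{>R'}g$. The projection is bounded on $L^2(\mu^{\pm1})$. The kernel of $\partial_p^2\omega$ is integrable and decays exponentially, so Taylor's formula gives
\[
i[\omega,\Phi]=\mu^{1/2}\bigl((\partial_p\omega)(D)+O_{L^2\to L^2}(K^3)\bigr)\mu^{1/2}.
\]
Up to a relative error $O(K^2)$ in $L^2$, the function $\mu^{1/2}g_+$ has frequencies $p\ge10R$. There $\partial_p\omega\ge5\alpha^2R$. Thus $\partial_\rho\int\Phi|g_+|^2\ge\alpha^2R\int\mu|g_+|^2-e\|g_+\|_{L^2}^2$, up to the pairing with $h$. We integrate in $\rho$ and add the $L^2$ identity. Negative frequencies are symmetric.
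\end{proof}

\begin{lemma}\label{oddsmooth}
Let $g$ be odd and $(i\partial_\rho-\omega)g=h$. Then
\begin{align*}
\|\jap X^{-5}\jap D^{1/2}g\|_{L^2L^2}&\les T^{-1/2}\bigl(\|g(T)\|_\bH+\|h\|_{L^1\bH}\bigr),\\
\|g\|_{L^\infty H^{1/2}}&\les\|\jap X^5\jap D^{1/2}h\|_{L^2L^2}\qquad\text{if }g(T)=0 .
\end{align*}
\end{lemma}

\begin{proof}
By Duhamel's formula, \eqref{Hineq} and duality, it suffices to prove the first bound for $h=0$. Lemma~\ref{smooth} handles $P_{>K}g$. For a dyadic piece $g_\sigma$ with $|p|\simeq\sigma\lesssim K$, the $TT^*$ kernel at fixed $X$ is $\lesssim\sigma\jap{\sigma^2(\rho-\rho')}^{-2}$. Hence $\sup_X\|\partial_Xg_\sigma\|_{L^2_\rho}\lesssim\sigma^{1/2}\|g_\sigma\|_{L^2}$. Now use $g_\sigma(\rho,0)=0$ and sum over $\sigma$.
\end{proof}

Let $v_{lin}=v[U_{lin}]$. It solves $(i\partial_\rho-\omega)v_{lin}=f$ up to a remainder. We apply the two lemmas to the contribution of each block and sum. This gives, at all times,
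\begin{equation}\label{vlin}
\|P_{>K}v_{lin}\|_\bH+\|\cA v_{lin}\|_\bH\les1,\qquad\|\cA v_{lin}\|_{L^2}\les\eps,\qquad\|\cA v_{lin}-v[\Theta\eta_0]\|_\bH\les\eps^{c_0}.
\end{equation}
For the last bound, note that $\cA U_{lin}-\Theta\eta_0=\Theta\eta_{rest}-\eta_{in}$. Where $\Theta=1$ and $t\le T_*+1$, its source is $V\eta_{rest}+\cN_1-\jap{Y,\cN-a^2q}Y$. The source is $O(\eps^2)$ for $t\le t_0+1$ and negligible in the rest of the region. So it obeys the bound for $f$ in \eqref{vbounds} with an extra factor $\eps^{c_0}$.

\section{Confinement in Frequency}

This section contains the main estimate of the paper. It requires no dispersion of the low frequencies.

\begin{proposition}\label{confine}
There is a constant $A_0=A_0(N,\gamma)$, independent of $\Lambda$, with the following property. Let $K_1=A_0K\le K_2\lesssim K$, and let $\cJ=[T,T']$ be part of a block. Suppose that on $\cJ$ we have $\|\psi\|_{L^2}\les\eps$ and
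\[
(i\partial_\rho-\omega)\psi=\cZ(\psi)+f+r\qquad\text{at frequencies }|p|\le K^{1/2},
\]
where
\begin{align}
\|P_{>K}\psi(T)\|_{L^2}^2+\|r\|_{L^1L^2}^2+\|\jap X^2f\|_{L^2L^2}^2&\les T^{-1},\label{H1}\\
\|P_{>K_2}\psi\|_{L^\infty L^2}^2+\iint\bigl(k+k*|\psi|^2\bigr)|P_{>K_2}\psi|^2\,dX\,d\rho&\les T^{-1}.\label{H2}
\end{align}
Then $\|P_{>K_1}\psi\|_{L^\infty L^2}^2\les T^{-1}$. The exponent in this bound depends only on the exponents in the hypotheses.
\end{proposition}

\subsection{Decomposition of the interactions}

For $c\in\mathbb R$ and $s>0$ let
\[
\nu_\rho(c,s)=\int_{c-s}^{c+s}|\hat\psi(\rho,p)|^2\,dp,\qquad\fm_\rho(c,s)=\sup_{s'\ge s}\nu_\rho(c,s')/s' .
\]
For a dyadic interval $I$ with center $c_I$ we write $\fm(I)=\fm(c_I,|I|)$. Since $\|\psi\|_{L^2}^2\le\eps^{3/2}$,
\begin{equation}\label{auto}
\fm(c,s)\le\eps\qquad\text{whenever }s\ge\eps^{1/2}.
\end{equation}
Let $\psi_I$ be the pieces of $\psi$ in a smooth partition of unity subordinate to the doubles of the dyadic intervals of length $|I|$. Only intervals in a bounded set will occur. Let $\fb\in(\frac1{2K},\frac1K]$ be a power of two, and let $\delta_1=\fb\delta$.

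Let $A$ be a large absolute constant and let $A'=A'(n)\gg A$. We call $(I,J)$ a \emph{separated pair} if $|I|=|J|\ge\delta_1$, $|c_J|\le|c_I|$ and $A|I|\le|c_I-c_J|\le A'|I|$. We set
\[
B_{IJ}(\rho)=\iint k(X-X')|\psi_I(X)|^2|\psi_J(X')|^2\,dX\,dX',\qquad B_I=\sum_{J:\ (I,J)\text{ separated}}B_{IJ}.
\]

A term of $\mathcal H_0$ is a form in $2l\ge4$ frequencies subject to $p_1-p_2+\dots-p_{2l}=0$. If all but one of them lie in an interval of length $\sigma$, then all of them lie in an interval of length $O(l\sigma)$. Consequently the smallest and the second largest frequency differ by an amount comparable to $\Delta=(\sum(p_i-p_1)^2)^{1/2}$. So do the second smallest and the largest.

We decompose the symbol smoothly according to $\Delta\simeq A_1s$, with dyadic $s>\delta_1$ and $A\ll A_1(n)\ll A'$. All smaller $\Delta$ are assigned to $s=\delta_1$. Then we localize each frequency to a doubled dyadic interval of length $s$. The resulting terms are the \emph{pieces of scale $s$}. Their symbols are smooth at scale $s$, so a piece with localized inputs $g_i$ is $\lesssim\int\prod_ik_s*|g_i|\,dX$. If $s>\delta_1$, its intervals contain two disjoint separated pairs, which remain separated if the intervals are moved by $10s$. By the Cauchy--Schwarz inequality,
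\begin{equation}\label{pair}
\|(k*|\psi_I|)(k*|\psi_J|)\|_{L^2}^2\les B_{IJ}.
\end{equation}
For $s=\delta_1$ we pair the intervals arbitrarily and use $B_{IJ}\le\delta_1$, which follows from Bernstein's inequality.

We argue by induction on a level $0\le j\le j_*$, where $j_*=\lceil(2N+2)/\gamma\rceil$. Let $C_1=100A'$, and put
\[
R_j=C_2^jK,\qquad\kappa_j=C_3^{j_*-j}\eps,\qquad A_0=C_2^{j_*},
\]
with $C_2=C_2(n)\gg A'C_1$ and $C_3=C_3(N,\gamma)$ large. An interval $I$ is \emph{$j$-active} at time $\rho$ if $|c_I|\ge R_j$ and $\fm_\rho(I)\le\kappa_j$. We will estimate
\[
\mathbf B_j=\int_\cJ\sum_{I\ j\text{-active}}|I|B_I\,d\rho,\qquad
\mathbf M_j=\|P_{>R_j}\psi\|_{L^\infty L^2}^2+\iint k|P_{>R_j}\psi|^2\,dX\,d\rho .
\]

Fix $j<j_*$ and let
\[
g(\rho)=\|r\|_{L^2}\|P_{>R_j}\psi\|_{L^2}+\|\jap X^2f\|_{L^2}\|k^{1/2}P_{>R_j}\psi\|_{L^2}.
\]
Since $k(X-X')\lesssim\jap X^2k(X')$, we have $\int(k*|f+r|)(k*|P_{>R_j}\psi|)\,dX\les g$. This controls the forcing in every identity localized to $|p|\ge2R_j$. We define the \emph{flux density} and its local averages by
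\[
\cF(\rho,\xi)=\delta_1+g(\rho)+\sum_{\substack{I\ j\text{-active}\\|\xi-c_I|\le C_1|I|}}B_I(\rho),\qquad
\beta(c,s)=\int_{-1}^1\cF(\rho,\xi)\Bigl\langle\frac{\xi-c}s\Bigr\rangle^{-2}d\xi,
\]
and we write $\beta(I)=\beta(c_I,|I|)$. Summing over all dyadic intervals of length at least $\delta$, and using \eqref{H1}, we obtain
\begin{equation}\label{sumbeta}
\mathbf F_j:=\sum_I\int_\cJ\beta(I)\,d\rho\les\mathbf B_j+(\mathbf M_j/T)^{1/2}+T^{-1}.
\end{equation}

A frequency $\xi$ is \emph{good} at time $\rho$ if $|\xi|\ge C_1R_j$ and $\fm_\rho(\xi,\delta_1)\le\kappa_j/C_1$. A piece of scale $s$ \emph{touches} $\xi$ if the convex hull of its intervals is within $2s$ of $\xi$. At each scale, $O(1)$ pieces touch a given point. If a piece of scale $s$ touches a good $\xi$, then its intervals satisfy $\fm(I)\le\kappa_j$, and so
\begin{equation}\label{bern}
\|\psi_I\|_{L^\infty}\lesssim\eps^{1/2}s .
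\end{equation}
Moreover, each of its separated pairs $(I,J)$ satisfies $|c_I|\ge\max(As/2,|\xi|-2A's)\ge R_j$. Thus $I$ is $j$-active, and $B_I$ occurs in $\cF(\rho,\xi')$ for all $|\xi'-\xi|\le s$.

\subsection{Persistence of low spectral density}

The next lemma uses conservation of momentum. The maximization in its proof is the sup-convolution from the theory of viscosity solutions~\cite{CIL}.

\begin{lemma}\label{persist}
Let $2C_1R_j\le|c|\le\frac12K^{1/2}$, $\delta\le s\le|c|/10$ and $\eps\le\kappa\le\kappa_j/(400C_1)$. Let $\cJ'\subset\cJ$ be an interval containing a time at which $\fm(c,s)\le\kappa$. If $s<\eps^{1/2}$, assume also that $\int_{\cJ'}\beta(c,s)\,d\rho\le K\eps s^2$. Then for all $\rho,\rho'\in\cJ'$,
\[
\fm_\rho(c,s)\le16\kappa,\qquad\nu_\rho(c,s)\les\nu_{\rho'}(c,4s)+s^{-1}\int_{\cJ'}\beta(c,s).
\]
\end{lemma}

\begin{proof}
Write $\nu(x)=\nu_\rho(c,x)$, and let
\[
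W(x)=\int(x-|p-c|)_+|\hat\psi|^2\,dp,\qquad M(\sigma)=\max_{x\in\mathbb R}\bigl(W(x)-50\kappa(x-\sigma)^2\bigr),\qquad D(\sigma)=M(2\sigma)-M(\sigma).
\]
The function $W$ is convex, with $W'=\nu$ on $(0,\infty)$. A maximizer $x_\sigma$ satisfies $100\kappa(x_\sigma-\sigma)=\nu(x_\sigma)$. It also satisfies $W(x_\sigma+h)+W(x_\sigma-h)-2W(x_\sigma)\le100\kappa h^2$ for all $h$. The left side is at least $\frac h2\nu_\rho(c\pm x_\sigma,\frac h2)$. Hence
\begin{equation}\label{contact}
\fm_\rho(c\pm x_\sigma,h)\le400\kappa\qquad\text{for all }h>0 .
\end{equation}
Using $x_\sigma+\sigma$ and $x_{2\sigma}-\sigma$ as competitors, we find
\begin{equation}\label{Dbounds}
\sigma\nu(\sigma)\le\sigma\nu(x_\sigma)\le D(\sigma)\le\sigma\nu(x_{2\sigma}).
\end{equation}

At the given time we have $x_\sigma\le2\sigma$ and $D(\sigma)\le4\kappa\sigma^2$ for all $\sigma\ge s$. We claim that $D(\sigma)\le8\kappa\sigma^2$ on $\cJ'$ for all $\sigma=2^ls$, $l\ge0$. For $\sigma\ge\eps^{1/2}$ this holds with room to spare, since $\|\psi\|_{L^2}^2\le\eps^{3/2}$. For the finitely many other $\sigma$ we argue by continuity. As long as the claim holds, \eqref{Dbounds} gives $x_\sigma\le2\sigma$ and $x_{2\sigma}\le4\sigma$.

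The function $M(\sigma)$ is Lipschitz in $\rho$, and almost everywhere its derivative equals $(\partial_\rho W)(x_\sigma)$. Therefore
\[
\partial_\rho D(\sigma)=\int a\,\partial_\rho|\hat\psi|^2\,dp,\qquad a(p)=(x_{2\sigma}-|p-c|)_+-(x_\sigma-|p-c|)_+ .
\]
The function $a$ is piecewise affine and supported in $|p-c|\le4\sigma$. Its corners $c\pm x_\sigma$ and $c\pm x_{2\sigma}$ are good by \eqref{contact}. Its kernel is $\lesssim\min(\sigma^2,X^{-2})\lesssim\sigma k$, so the forcing contributes $\les\sigma g$.

In the contribution of $\cZ$, the symbols of $\mathcal H_0$ are multiplied by $a(p_1)-a(p_2)+\dots-a(p_{2l})$. This factor vanishes on every piece that does not touch a corner. On a piece of scale $s'$ that touches a corner $\xi$, we may subtract $a(\xi)$ from $a$ if $s'\le\sigma$. In either case the localized multiplier has a kernel $\lesssim\min(\sigma,s')k$. By \eqref{pair} and \eqref{bern}, the piece contributes $\les\min(\sigma,s')(B_{IJ}+B_{I'J'})$, where $(I,J)$ and $(I',J')$ are its two pairs. Summing, with only logarithmic losses,
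\[
|\partial_\rho D(\sigma)|\les\int_{|\xi-c|\le5\sigma}\cF\,d\xi\lesssim(\sigma/s)^2\beta(c,s).
\]
Thus $D(\sigma)$ varies by at most $\kappa\sigma^2$ for $\sigma<\eps^{1/2}$, which proves the claim. Both assertions now follow from \eqref{Dbounds}, the second by integrating the last display with $\sigma=s$.
\end{proof}

\subsection{Moving cut-offs}

For each dyadic interval $P$ we divide $\cJ$ into consecutive \emph{$P$-slabs} on which $\int\beta(P)\,d\rho=K^4\eps|P|^2$. On the last slab the integral may be smaller. The number $N_P$ of break points satisfies
\begin{equation}\label{breaks}
N_P\les\eps^{-1}|P|^{-2}\int_\cJ\beta(P)\,d\rho .
\end{equation}
If $|P|>\delta_1$, we divide $P$ into $\fb$ equal children. During each $P$-slab we \emph{mark} the $\fb/2$ children for which $\fm$ is smallest at the beginning of that slab.

Let $P_0$ be a dyadic interval in $2C_1R_j\le|p|\le\frac12K^{1/2}$ with $|P_0|\ge\delta_1$. We call it a root. At time $\rho$ we descend from $P_0$, choosing at each step a marked child uniformly at random, until the length is at most $\delta_1$. The center $\xi$ of the last interval is the \emph{cut point}. The number of steps is $O(N/\gamma)$. We record three properties.

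\begin{itemize}
\item[(C1)] The probability that $\xi$ lies in a given interval of length $s'\ge\delta_1$ is $\lesssim s'/|P_0|$. Hence $\mathbb E\,\cF(\rho,\xi)\lesssim\beta(P_0)/|P_0|$.
\item[(C2)] If $\fm_\rho(P_0)\le C\kappa_{j+1}$ with $C=C(n)$, then every interval $P$ that can be reached at time $\rho$ has $\fm_\rho(P)\lesssim\eps$, and $\xi$ is good.
\item[(C3)] The law of $\xi$ changes only at break points. At a break point of a reachable $P$, probability $\lesssim|P|/|P_0|$ is redistributed within $P$.
\end{itemize}

Only (C2) needs proof. Suppose that $\fm_\rho(P)\le\kappa$ with $\kappa\ge\eps$. By Lemma~\ref{persist} or \eqref{auto}, $\fm(P)\le16\kappa$ at the beginning of the current $P$-slab. By the weak $(1,1)$ maximal inequality, the marked children $P'$ have $\fm(P')\le C\kappa$ at that time. On this slab $\int\beta(P')\lesssim\int\beta(P)\le K^2\eps|P'|^2$. So Lemma~\ref{persist} or \eqref{auto} gives $\fm_\rho(P')\le16C\kappa$. Each step loses an absolute factor, and $C_3$ is chosen to cover all steps.

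\subsection{The interaction Morawetz estimate}

\begin{lemma}\label{step}
We have $\mathbf B_{j+1}\les\eps(\mathbf F_j+\mathbf M_j)+T^{-1}$ and $\mathbf M_{j+1}\les\mathbf F_j+T^{-1}$.
\end{lemma}

\begin{proof}
If $|c_I|>3K_2$, then $\int B_I\,d\rho\les T^{-1}$ by \eqref{H2}. Since $\sum|I|\les1$, these intervals contribute $\les T^{-1}$. So fix a separated pair $(I,J)$ with $R_{j+1}\le|c_I|\le3K_2$, and let $s=|I|$.

\medskip
\noindent\underline{\emph{The functional}:}
On each side of each of $c_I$ and $c_J$, choose a root of length $s$ whose points have distance between $3s$ and $10s$ from that center, and at least $s$ from the origin. These four intervals do lie in $|p|\ge2C_1R_j$: either $s\ge R_{j+1}/(4A')$, or they all lie in $|p|\ge R_{j+1}/2$. Take independent cut points $\xi_1<\xi_2$ around $I$ and $\xi_3<\xi_4$ around $J$. Let $a$ and $a'$ be the indicator functions of $[\xi_1,\xi_2]$ and $[\xi_3,\xi_4]$, mollified at scale $\delta$. Their kernels are $\lesssim k$. Put
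\[
\varphi=a(D)\psi,\qquad\varphi'=a'(D)\psi,\qquad\tilde k=k*k_s,\qquad\Psi=\int_{-\infty}^X\tilde k*|\varphi'|^2,
\]
\[
Q=\int\Psi|\varphi|^2\,dX,\qquad\cB=\int\bigl(\tilde k*|\varphi'|^2\bigr)|\varphi|^2\,dX .
\]
Then $B_{IJ}\lesssim\cB$ for every choice of the cut points.

We work on an $I$-slab containing a time at which $I$ is $(j+1)$-active. By Lemma~\ref{persist}, $\fm(I)\le16\kappa_{j+1}$ throughout this slab. By (C2) all cut points are good, and
\begin{equation}\label{sizes}
\|\varphi\|_{L^2}^2+\|\varphi'\|_{L^2}^2+\|\Psi\|_{L^\infty}\les\eps s,\qquad\|\varphi\|_{L^\infty}^2+\|\varphi'\|_{L^\infty}^2\lesssim\eps s^2 .
\end{equation}

\medskip
\noindent\underline{\emph{The derivative for fixed cut points}:}
The linear current of $|\varphi|^2$ has symbol $(\omega(p)-\omega(p'))/(p-p')$. It differs from $\partial_p\omega(c_I)|\varphi|^2$ by at most $C\alpha^2s\,k_s*|\varphi|^2$, with $C$ absolute. The same holds for $\varphi'$, and $|\partial_p\omega(c_I)-\partial_p\omega(c_J)|\ge\frac12A\alpha^2s$. For large $A$, the linear flow therefore contributes at least $\alpha^2s\cB$ to $\pm\partial_\rho Q$, the sign being that of $c_I-c_J$.

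The nonlinear term in the equation for $\varphi$ contributes $2\Im\int\Psi\bar\varphi\,a(D)\cZ(\psi)$. We write $a(D)\cZ(\psi)=\cZ(\varphi)+\mathcal R$. By \eqref{localmass} and \eqref{sizes}, $\cZ(\varphi)$ contributes $\les\eps s^2\cB$, which is absorbed. The term with $\mathcal R$ is a form in $(\Psi\varphi,\psi,\dots,\psi)$ whose symbol has the factor $a(p_1)-a(p_2)\cdots a(p_{2l})$. So only pieces that touch $\xi_1$ or $\xi_2$ survive. On such a piece, of scale $s'$, we estimate the two terms of this factor separately and split $\Psi=P_{\le s'}\Psi+P_{>s'}\Psi$.

The first part moves frequencies by at most $2s'$. By \eqref{pair}, it contributes $\les\|\Psi\|_{L^\infty}\cF(\xi_i)\les\eps s\,\cF(\xi_i)$. The second part satisfies $|P_{>s'}\Psi|\lesssim(k*\partial_X\Psi)/s'$. One of the two pairs of the piece does not involve the first input. We estimate that pair by \eqref{pair} and the other factors $\psi$ by \eqref{bern}. The contribution is
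\[
\les\frac1{s'}\,\|(k*\partial_X\Psi)\varphi\|_{L^2}\cdot\eps^{1/2}s'\cdot\cF(\xi_i)^{1/2}\les\eps s\,\cB^{1/2}\cF(\xi_i)^{1/2}.
\]
The forcing contributes $\les\eps s\,g$.

The terms coming from the equation for $\varphi'$ are symmetric, with one exception. If the support of $a'$ can meet $|p|<2R_j$, then $g$ does not control the forcing. In this case $s\gtrsim K$, so there are only $O(1)$ such pairs. For these the time integral of the forcing term is $\les\sup\|\varphi\|_{L^2}^2\cdot\eps\|f+r\|_{L^1L^2}\les\eps\mathbf M_j$. Apart from that term, taking expectations and using (C1) gives
\begin{equation}\label{mora}
sB_{IJ}\lesssim\pm\partial_\rho\mathbb EQ+K^{-C}\eps\,\beta(I)
\end{equation}
between break points.

\medskip
\noindent\underline{\emph{The jumps}:}
Suppose that $\xi_1$ moves within a reachable interval $P$. The other cut points are treated in the same way. Then $\varphi$ changes by a function with frequencies in $3P$, whose Fourier transform is bounded by $|\hat\psi|$. We use $\fm(P)\lesssim\eps$. Frequencies within $10|P|$ of $P$ contribute $\les\|\Psi\|_{L^\infty}\eps|P|$ to the change of $Q$. Since $|\hat\Psi(p)|\les\eps s/|p|$ for $p\ne0$, frequencies at a larger dyadic distance $s'$ contribute $\les(\eps s/s')\cdot\eps^{1/2}|P|\cdot\eps^{1/2}s'$. So $Q$ changes by $\les\eps^2s|P|$. By (C3) and \eqref{breaks}, the sum of all jumps of $\mathbb EQ$ is
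\[
\les\sum_PN_P\,\frac{|P|}s\,\eps^2s|P|\les\eps\sum_P\int_\cJ\beta(P)\lesssim\eps\int_\cJ\beta(I).
\]
Here $P$ runs through the four roots and their boundedly many generations of descendants.

\medskip
\noindent\underline{\emph{The boundary terms}:}
We have $Q\les\eps s\,\nu(c_I,11s)\lesssim\eps^2s^2$. If $N_I\ge1$, the boundary terms of all $I$-slabs add up to $\les N_I\eps^2s^2\les\eps\int_\cJ\beta(I)$. If $N_I=0$, the only slab is $\cJ$, and Lemma~\ref{persist} gives $Q\les\eps s\,\nu_T(c_I,44s)+\eps\int_\cJ\beta(I)$. We now integrate \eqref{mora} and sum over all pairs. By \eqref{H1}, $\sum\nu_T(c_I,44|I|)\les T^{-1}$. This proves the bound for $\mathbf B_{j+1}$.

\medskip
\noindent\underline{\emph{The bound for $\mathbf M_{j+1}$}:}
By \eqref{H2} it suffices to treat $O(1)$ intervals $I$ of length $s\simeq R_{j+1}/A$ that cover $R_{j+1}\le|p|\le3K_2$. By \eqref{auto}, Lemma~\ref{persist} and (C2) apply on all of $\cJ$. The former gives $\sup_\rho\nu_\rho(c_I,11s)\les T^{-1}+\mathbf F_j$. Now repeat the above argument with the fixed weight $\Psi=\int_{-\infty}^X\tilde k$. The velocity satisfies $|\partial_p\omega(c_I)|\gtrsim A\alpha^2s$, while $\|\Psi\|_{L^\infty}+\|\partial_X\Psi\|_{L^\infty}+s^{-1}\les1$. We obtain $\iint k|\psi_I|^2\les T^{-1}+\mathbf F_j$.
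\end{proof}

\begin{proof}[Proof of Proposition~\ref{confine}]
Let $\mathbf Y_j=\mathbf M_j+\eps^{-1/2}\mathbf B_j$. By \eqref{sumbeta} and Lemma~\ref{step},
\[
\mathbf Y_{j+1}\les\eps^{1/2}\mathbf Y_j+(\mathbf Y_j/T)^{1/2}+T^{-1},\qquad\text{hence}\qquad\mathbf Y_{j+1}\le K\mathbf Y_j+K^{-C}T^{-1},
\]
with $C$ independent of $j$. Bernstein's inequality gives $\mathbf Y_0\le\eps^{-N-1}$. Since $K^{j_*}\le\eps^{2N+2}$, we conclude that $\mathbf Y_{j_*}\les T^{-1}$.
\end{proof}

\section{High Frequency Estimates}\label{sec:high}

We return to the solution $\psi$ of \eqref{eqpsi} and show that its high frequencies evolve almost linearly.

\begin{proposition}\label{high}
There is $K_3$, with $K_3/K$ depending only on $N$ and $\gamma$, such that the following holds. Suppose that $\|P_{>K}\psi(T)\|_{H^{1/2}}\les T^{-1/2}$, and let
\[
(i\partial_\rho-\omega)e=P_{>K_3}\cZ(\psi)+\cM(\psi)+T^{-1}\cQ(\psi),\qquad e(T)=0 .
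\]
Then $\|e\|_{L^\infty H^{1/2}}+\|\jap X^{-5}\jap D^{1/2}\cA e\|_{L^2L^2}\les\eps^cT^{-1/2}$ on the block.
\end{proposition}

\begin{proof}
Assume on an initial part of the block that
\begin{equation}\label{boot2}
\|P_{>K_1}\psi\|_{L^\infty H^{1/2}}\le K^{-C_4}T^{-1/2}.
\end{equation}
We recover this bound with an absolute exponent independent of $C_4$. This is possible because each use of \eqref{boot2} comes with a gain $\eps^c$. By continuity, \eqref{boot2} then holds on the whole block for a suitable absolute $C_4$.

Let $K_c=100nK_1$, $\psi_c=P_{\le K_c}\psi$ and $h=\psi-\psi_c$. Each term of $\cQ(\psi)$ contains a factor with frequency $\gtrsim1$. Hence $\|T^{-1}\cQ(\psi)\|_{L^1H^{1/2}}\les\eps T^{-1/2}$. Each term of $P_{\le K^{1/2}}\cM(\psi)$ contains two such factors.

\medskip
\noindent\underline{\emph{Dispersion of $h$}:}
We claim that
\begin{equation}\label{hdisp}
\|h^\sharp\|_{L^2L^\infty}\les\eps^c .
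\end{equation}
Frequencies above $R\ge1$ contribute $\les R^{-1/8}$, by \eqref{boot2}. For the others we use time intervals of length $\tau=\eps^{-1/2}$. The kernel of the propagator composed with $P_{\le R}$ is $\lesssim R^C|\rho-\rho'|^{-1/2}$. By a $TT^*$ argument, this operator maps $L^2$ to $L^2L^\infty$ on such an interval with norm $\lesssim R^C\tau^{1/4}$. The nonlinear terms in the equation for $h$ contain a factor $P_{>K_1}\psi$, so they are $\les\eps T^{-1/2}$ in $L^2$. Squaring Duhamel's formula and summing over the $O(T/\tau)$ intervals gives
\[
\|(P_{\le R}h)^\sharp\|_{L^2L^\infty}^2\les R^C\tau^{1/2}\bigl(\tau^{-1}+\tau T^{-1}\bigr)\lesssim R^C\eps^{1/4}.
\]
We take $R$ to be a small negative power of $\eps$.

\medskip
\noindent\underline{\emph{Transport of $|\psi_c|^2$}:}
We verify the hypotheses of Lemma~\ref{smooth} for $d=\eps^{-1/2}|\psi_c|^2$ and $R=CK_c$, with $C$ absolute. The linear current is at most $C\alpha^2K_c\,k_{K_c}*|\psi_c|^2$. By \eqref{localmass}, $\cZ(\psi_c)$ contributes $\les\eps^2\mu$ to $\partial_\rho\Phi$. In $\bar\psi_c\bigl(P_{\le K_c}\cZ(\psi)-\cZ(\psi_c)\bigr)$ we expand $\psi=P_{\le K_1}\psi+P_{>K_1}\psi$.
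\begin{itemize}
\item The terms without $P_{>K_1}\psi$ cancel.
\item The terms with one such factor cancel unless its frequency is at least $K_c/2$. Their total frequency is then at least $K$, and they become negligible after convolution with $k_{K^3}$.
\item The terms with two or more such factors are $\les\eps^2$ in $L^1_{\rho,X}$. So is $\bar\psi_cP_{\le K_c}\cM(\psi)$.
\end{itemize}
The terms involving $\cQ$, $f$ and $r$ are $\les\eps$ in $L^1_{\rho,X}$. Thus Lemma~\ref{smooth} applies, and $(\psi_c^\sharp)^2+k*|\psi_c|^2\les\eps^{1/2}\mu$.

\medskip
\noindent\underline{\emph{Iteration}:}
Let $R'\ge20CK_c$ with $R'\simeq K$. The local $H^{1/2}$ norm of $\mathcal D_{R'}:=(\cZ+\cM)(\psi)-(\cZ+\cM)(P_{\le R'}\psi)$ is $\les(\eps^{1/2}\mu+\|h^\sharp\|_{L^\infty}^2)(P_{>R'}\psi)^\sharp$. By \eqref{hdisp},
\begin{equation}\label{DR}
\|\mathcal D_{R'}\|_{S'}\les\eps^c\|P_{>R'}\psi\|_S .
\end{equation}
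Since $P_{>4nR'}(\cZ+\cM)(\psi)=P_{>4nR'}\mathcal D_{R'}$, Lemma~\ref{smooth} gives
\[
\|P_{>4nR'}\psi\|_S\le K^{-C}T^{-1/2}+\eps^{c}\|P_{>R'}\psi\|_S,
\]
with $C$ independent of $C_4$. We start from the trivial bound $\|P_{>R'}\psi\|_S\les T^{1/2}$ and iterate $O(N)$ times. This produces $K_2$, with $K_2/K$ independent of $\Lambda$, such that
\begin{equation}\label{Sbound}
\|P_{>K_2}\psi\|_S\les T^{-1/2}.
\end{equation}

\medskip
\noindent\underline{\emph{Conclusion}:}
Splitting $\psi=\psi_c+h$, we see that \eqref{hdisp} and \eqref{Sbound} imply \eqref{H2}. They also imply $\|\psi^\sharp(P_{>K_2}\psi)^\sharp\|_{L^2L^2}\les\eps^cT^{-1/2}$. We estimate the second high frequency factor in $P_{\le K^{1/2}}\cM(\psi)$ by \eqref{hdisp} and obtain
\begin{equation}\label{Mlow}
\|P_{\le K^{1/2}}\cM(\psi)\|_{L^1H^{1/2}}\les\eps^cT^{-1/2}.
\end{equation}
So Proposition~\ref{confine} applies, with $\cM$ and $\cQ$ included in $r$, and with exponents independent of $C_4$. Together with \eqref{Sbound} it improves \eqref{boot2}.

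Let $K_3=4nK_2$. By \eqref{DR}, the part of $e$ generated by $P_{>K_3}(\cZ+\cM)(\psi)$ is $\les\eps^cT^{-1/2}$ in $S$. The rest of the forcing is $\les\eps^cT^{-1/2}$ in $L^1H^{1/2}$ by \eqref{Mlow}, and Lemma~\ref{oddsmooth} applies to its odd part.
\end{proof}

We now fix $\Lambda=2K_3/K$. Write $\psi=v_{lin}+\psi_{err}+\zeta$, where $\zeta$ solves $(i\partial_\rho-\omega)\zeta=P_{\le K_3}\cZ(\psi)$ on each block and vanishes at $\rho=t_0/2$. By the choice of $\Lambda$, $P_{>K}\zeta=0$ at the beginning of every block. As long as $\|\psi_{err}\|_\bH\le1$, the hypothesis of Proposition~\ref{high} therefore follows from \eqref{vlin} and \eqref{Hineq}, with the same exponent on all blocks. Each block then adds $\les\eps^c$ to $\|\psi_{err}\|_\bH$. By induction, the proposition applies on all $O(\log\frac1\eps)$ blocks.

\section{The Incoming Field and Proof of Theorem~\ref{main}}

\subsection{Low frequencies near the kink}

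The map $\cZ$ is odd and commutes with reflection. So every term of $\cA\cZ(\psi)-\cZ(\cA\psi)$ contains both $\psi$ and its reflection. By \eqref{vbounds} this difference is a remainder. Hence
\begin{equation}\label{oddsplit}
\cA\psi=\psi_1+\zeta_1,\qquad\psi_1=\cA v_{lin}+e_1,\qquad(i\partial_\rho-\omega)\zeta_1=P_{\le K_3}\cZ(\psi_1+\zeta_1),
\end{equation}
with $\zeta_1=0$ at $\rho=t_0/2$. By Proposition~\ref{high} and Lemma~\ref{oddsmooth}, summed over the blocks,
\begin{equation}\label{e1}
\|e_1\|_\bH\les\eps^c,\qquad\|e_1\|_{L^2}\les\eps,\qquad\|\jap X^{-5}\jap D^{1/2}e_1\|_{L^2L^2}\les\eps^cT^{-1/2}.
\end{equation}

Let $\chi_1(y)$ be a smooth even cut-off, equal to $1$ for $|y|\le0.6$ and to $0$ for $|y|\ge0.9$. We compare $\zeta_1$ with the odd solution to
\[
(i\partial_\rho-\omega)\tilde\zeta=P_{\le K_3}\cZ(\tilde\psi),\qquad\tilde\psi=\chi_1\psi_1+\tilde\zeta,\qquad\tilde\zeta|_{\rho=t_0/2}=0 .
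\]

\begin{lemma}\label{interior}
We have $\|\tilde\zeta\|_{L^\infty\bH}+T^{1/2}\|\jap X^{-5}\jap D^{1/2}\tilde\zeta\|_{L^2L^2}\les\eps^c+\eps^{2c_0}$. The difference $\zeta_1-\tilde\zeta$ is negligible for $|y|\le\frac13$.
\end{lemma}

\begin{proof}
By \eqref{vlin} and \eqref{e1}, $\|\psi_1\|_\bH\les1$ and $\|\psi_1-v[\Theta\eta_0]\|_\bH\les\eps^c+\eps^{c_0}$. We apply \eqref{Hineq} to this difference and Lemma~\ref{eta0} to $\eta_0$. Since $\tanh1<0.77$ and $t-t_0+|x|\ge|\rho-t_0|$ for $t\ge t_0$, we get
\[
\|(\chi_1\psi_1)^\sharp\|_{L^2L^\infty}\les\eps^c+\eps^{c_0}.
\]
The characterization of $\bH$ by finite differences gives $\|\cZ(g)\|_\bH\lesssim\|g^\sharp\|_{L^\infty}^2\|g\|_\bH$ whenever $g^\sharp\le1$. By \eqref{Hineq}, $\|\tilde\zeta^\sharp\|_{L^2L^\infty}\les\|\tilde\zeta\|_{L^\infty\bH}$. A continuity argument now yields
\begin{equation}\label{tame}
\int_{t_0/2}^{T_*}\bigl(\|\tilde\psi^\sharp\|_{L^\infty}^2+\|\cZ(\tilde\psi)\|_\bH\bigr)\,d\rho\les\eps^c+\eps^{2c_0}.
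\end{equation}
The first assertion follows from Lemma~\ref{oddsmooth}.

The difference $\sigma=\zeta_1-\tilde\zeta$ has frequencies $|p|\le2K_3$, and $\|\sigma\|_{L^\infty}\les\eps$. We use a weight whose transition region moves inwards faster than such waves:
\[
\vartheta=\bigl(1+e^{K^3\rho(|y|-y_0(\rho))}\bigr)^{-1},\qquad y_0(\rho)=\tfrac12-K^{1/2}\log(2\rho/t_0)\in[0.4,0.5].
\]
Let $E=\int\vartheta|\sigma|^2\,dX$ and $D=\int\vartheta(1-\vartheta)|\sigma|^2\,dX$. Up to negligible errors, $\partial_\rho\vartheta\le-\frac12K^{7/2}\vartheta(1-\vartheta)$. Both $\vartheta$ and $1-\vartheta$ vary by bounded factors over distances $O(K^{-3})$ in $X$. All kernels below may be truncated at distance $K^{-3}$ with negligible errors. In particular $(1-\chi_1)\psi_1$ does not contribute.

On the frequencies of $\sigma$, the multiplier $\omega-1$ has a kernel with first moment $O(K)$. So the linear flow contributes $O(K^4D)$ to $E'$. Let $\sigma^*(X)$ be the $L^2$ norm of $\sigma$ within distance $2K^{-3}$ of $X$. The nonlinear terms contribute $\les\int\vartheta|\sigma|\sigma^*\bigl(\|\tilde\psi^\sharp\|_{L^\infty}^2+(\sigma^*)^2\bigr)dX$. In the quartic part we write $\vartheta=\vartheta(1-\vartheta)+\vartheta^2$, which bounds it by $K^{-C}(\eps^2D+E^2)$. The terms with $D$ are absorbed, and
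\[
E'\le K^{-C}\bigl(\|\tilde\psi^\sharp\|_{L^\infty}^2E+E^2\bigr)+O(\eps^M)\qquad\text{for every }M .
\]
By \eqref{tame} and Gronwall's inequality, $E$ is negligible.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}

By \eqref{oddsplit},
\[
v[\eta_{in}]=\cA(v-v_{lin})=e_1+\tilde\zeta+(\zeta_1-\tilde\zeta)-\cA\cT(v).
\]
We estimate the four terms by \eqref{e1}, Lemma~\ref{interior} and \eqref{vbounds}, noting that $\jap X^{-5}\lesssim T^{-5}$ for $|y|\ge\frac14$. This gives
\[
\|\jap X^{-5}\jap D^{1/2}v[\eta_{in}]\|_{L^2L^2}\les(\eps^c+\eps^{2c_0})T^{-1/2}
\]
on every block. In the region $|x|\le t^{1/2}$ we return to the variables $(t,x)$. For $|x|\ge t^{1/2}$, the weight $\jap x^{-5}$ and the crude bound $O(\eps^2t)$ for the energy norm of $\eta_{in}$ suffice. Summing over the blocks and using \eqref{reduce}, we obtain
\[
\|\eta_{rest}\|_*\les\eps^c+\eps^{2c_0}.
\]
We choose $c_0=\min(c/2,1/4)$. Then we choose $\gamma$ so small that each of the finitely many absolute powers of $K^{-1}$ above is dominated by the square root of the accompanying gain. This strictly improves the second bound in \eqref{boot}.

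Let $E$ be as in Proposition~\ref{ode}, and let $\bar E=\max(E,(\Gamma t)^{-1})$. Almost everywhere $|\frac d{dt}\bar E^{-1}-\Gamma|\le\Gamma^2t^2|R|$. Hence
\begin{equation}\label{final}
\bar E(t)^{-1}=\bar E(t_0)^{-1}+\Gamma(t-t_0)+O(\eps^{c_0/2}t).
\end{equation}
Since $\bar E(t_0)\lesssim t_0^{-1}$, we get $|z|\le Ct^{-1/2}$, where $C$ depends only on the data. For large $C_*$ this improves the first bound in \eqref{boot}. By continuity, \eqref{boot} holds with $T_*=t_0+\eps^{-N}$. The first two estimates in \eqref{thm1} follow from \eqref{ptwise} and the local bounds for $\eta_{data}$ and $\eta_{main}$.

If $z(t_0)\ne0$, then $E(t_0)\simeq t_0^{-1}$. For any fixed $b>0$, identity \eqref{final} holds with $E$ in place of $\bar E$ as long as $E\ge b/t$. For small $b$ it implies $E\ge2b/t$. So it holds up to $T_*$, which is \eqref{thm2}.

It remains to prove the bound in the cone, where $|y|<0.3$. Since $U=\chi\,\cA U$, we have $v^\sharp\lesssim(\cA v)^\sharp$, and hence $v^\sharp\lesssim(\cA\psi)^\sharp$. By \eqref{Hineq} and Lemma~\ref{interior} this is $\les T^{-1/2}$ for $|y|<0.3$. Thus $\cT(v)^\sharp\les T^{-1}$ there. In the identity
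\[
v[\Theta\eta_{rest}]=\bigl(\cA v_{lin}-v[\Theta\eta_0]\bigr)+e_1+\tilde\zeta+(\zeta_1-\tilde\zeta)-\cA\cT(v),
\]
the first three terms are $\les\eps^{c_0}$ in $\bH$. Since $|\omega^{-1/2}g|\lesssim g^\sharp$, we conclude from \eqref{Hineq} that $|\eta_{rest}|\les\eps^{c_0}t^{-1/2}$ for $|x|\le t/4$ and $t\ge t_0+1$. Lemma~\ref{eta0} controls $\eta_0$, and \eqref{orb} covers $t\le t_0+1$. Translating time back completes the proof.\qed

\end{document}
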